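# Kneser's theorem and small agreeable sets: PPAD-hardness and membership in PPADS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suksompong deduced from the Lovász–Kneser theorem that $n$ agents with monotone preferences over $m$ items always have an agreeable set of size at most $(m+n)/2$. He asked whether finding one is hard. We prove that this problem is PPAD-hard, as is the search problem for the Lovász–Kneser theorem itself. Both need $2^{m^{\Omega(1)}}$ queries. Hardness persists with only $m^\gamma$ agents and an allowance of $m/2+m^{1/2-\gamma}$ items, and the exponent $1/2$ is optimal. We also prove that both problems lie in PPADS. Hence the suggestion that the Kneser problem is PPA-complete is false unless PPA ⊆ PPADS, and it is false relative to an oracle.

## 1. Introduction

The Kneser graph $K(m,k)$, where $m\ge 2k\ge2$, has the $k$-subsets of $[m]$ as vertices, with disjoint sets adjacent. Lovász [L] proved that its chromatic number is $m-2k+2$.

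A set $T\subseteq[m]$ is *agreeable* for utilities $u_1,\dots,u_n$ if $u_i(T)\ge u_i(T^c)$ for every $i$. For monotone utilities, Suksompong [S] proved that some agreeable set has size at most $\min\{m,\lfloor(m+n)/2\rfloor\}$, and that this bound is tight.

These theorems define two total search problems, with $m$ given in unary.

* **Kneser.** Given a circuit that colors $K(m,k)$ with at most $m-2k+1$ colors, find a monochromatic edge.
* **Agreeable-Set.** Given circuits for $u_1,\dots,u_n$, find an agreeable set of size at most $\min\{m,\lfloor(m+n)/2\rfloor\}$, or a violation of monotonicity.

Consider a directed graph with in- and out-degrees at most one, given by predecessor and successor circuits, together with a source. End-of-Line asks for a sink or another source, and defines PPAD. Sink-of-Line asks for a sink, and defines PPADS. The undirected version defines PPA. We have PPAD ⊆ PPA ∩ PPADS.

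### Previous results

Suksompong [S] gave efficient algorithms for two and three agents with responsive preferences. He asked about hardness for a class such as PPAD or PLS. Goldberg et al. [GHIMS] gave polynomial-time algorithms for additive utilities and for any constant number of monotone agents. Manurangsi and Suksompong [MS] studied the different problem of approximating the smallest agreeable set.

Kneser lies in PPA, and Deng, Feng and Kulkarni [DFK] suggested that it is PPA-complete. Haviv proved PPA-completeness for the analogous problem on Schrijver's subgraphs [H1], and gave a randomized $m^{O(1)}k^{O(k)}$-time algorithm for Kneser [H2]. He notes that no hardness result for Kneser is known [H3], and asks for query lower bounds [H1].

A partition $(T,T^c)$ is a *consensus halving up to $c$ goods* if every agent weakly prefers each part to the other after some set of at most $c$ goods is removed from the other. For monotone utilities, one exists with $c=O(\sqrt{n\log n})$ ([HMMS]; see also [DF]). Hollender et al. [HMMS] ask for a hardness result for finding it.

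### New results

**Theorem 1.** Fix $0<\gamma<1/4$. Each of the following tasks is PPAD-hard. In the black-box model, each needs $2^{m^{\Omega(1)}}$ queries, even with randomization.

* **(a)** Given at most $m^\gamma$ monotone utilities, find an agreeable set of size at most $m/2+m^{1/2-\gamma}$. This holds even for submodular utilities.
* **(b)** Given a coloring of $K(m,\,m/2-\lfloor m^{1/2-\gamma}\rfloor)$ with at most $m^\gamma$ colors, where $m$ is even, find a monochromatic edge.
* **(c)** Given at most $m^\gamma$ monotone utilities, find a consensus halving up to $m^{1/2-\gamma}$ goods.

In particular, Kneser and Agreeable-Set are PPAD-hard.

**Theorem 2.** Kneser and Agreeable-Set belong to PPADS.

The proof of Theorem 2 relativizes, and PPA ⊄ PPADS relative to an oracle [BCEIP]. This gives the following.

**Corollary 3.** Neither problem is PPA-hard unless PPA ⊆ PPADS. No relativizing reduction proves either problem PPA-hard.

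Section 5 shows that the exponent $1/2$ in Theorem 1(a) is optimal.

Thus both problems are PPAD-hard and lie in PPA ∩ PPADS. We do not decide whether they lie in PPAD, and we do not prove hardness for the narrower class of responsive preferences.

The proofs of Theorems 1 and 2 are independent. Auxiliary notation is local to each section.

## 2. Hardness

Brouwer's theorem forbids a continuous rule that selects a few positive coordinates from every nonzero nonnegative vector. We build a rule that fails only at points that solve a hard Brouwer instance. A tournament then makes its Lipschitz constant an arbitrarily small power of the dimension. That is small enough to transfer the rule to the discrete cube.

Gao et al. [GRRS] also compose hard instances recursively to reduce the number of Sperner colors that meet at a point. Their precision is exponential in the dimension, which we cannot afford here.

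Write $\|\cdot\|$ for the Euclidean norm and $\|x\|_*=\|x\|/\sqrt{\dim x}$. Put $x^\pm=\max(\pm x,0)$, coordinatewise. We use two published results.

**Fact A** (Rubinstein [R, Theorem 1.4 and §§3–4]). There are absolute constants $L$ and $0<\varepsilon\le1$ with the following property. An End-of-Line instance on $\nu$-bit strings yields an $L$-Lipschitz map $F:[-1,1]^\lambda\to[-1,1]^\lambda$, with $\lambda=\Theta(\nu)$, computable to any precision in polynomial time. Any $x$ with $\|F(x)-x\|_*\le\varepsilon$ yields a solution in polynomial time. In the black-box model, finding such an $x$ needs $2^{\Omega(\lambda)}$ randomized queries.

By padding, and decreasing $\varepsilon$ by a constant factor, we may assume that $\lambda$ is a large power of two. Extend $F$ to $\mathbb R^\lambda$ by first projecting onto the cube. The projection of an $\varepsilon$-fixed point is again an $\varepsilon$-fixed point.

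**Fact B** (Capalbo, Reingold, Vadhan and Wigderson [CRVW]). There are constants $D$ and $\alpha>0$ with the following property. For every large power of two $N$, one can construct in polynomial time a bipartite graph with left side $[N]$, right side $[N/2]$ and left degrees at most $D$, in which every left set $X$ with $|X|\le\alpha N$ has at least $\frac34D|X|$ neighbors.

Counting edges shows that at least $D|X|/2$ right vertices have exactly one neighbor in such an $X$.

### 2.1 Removing a constant fraction of the coordinates

Put $b=2\lambda$, $c_0=\varepsilon/24$ and $\delta=c_0^2/4$. For $a=(u,v)\in\mathbb R_+^\lambda\times\mathbb R_+^\lambda$ with $\|a\|_*=1$, define
$$x=2(u-v),\qquad w=a-\tfrac12\big(F(x)^+,F(x)^-\big),\qquad z=w^+,\qquad G(a)=(z-\bar z-\delta)^+,$$
where $\bar z$ is the mean of the coordinates of $z$. Extend $G$ to $\mathbb R_+^b$ by $G(ra)=rG(a)$ for $r\ge0$.

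Call $a$ and its positive multiples *bad* if $\|F(x)-x\|_*\le\varepsilon/2$. A computation is *clean* if it never calls $G$ at a bad argument.

**Lemma 4.** The map $G$ is $O(1)$-Lipschitz. It always satisfies $0\le G(a)\le a$ and $|\operatorname{supp}G(a)|\le b/(1+\delta)$. If $a$ is not bad, then $\|G(a)\|\ge\delta\|a\|$.

*Proof.* On the sphere $\|a\|_*=1$, the map is a composition of $O(1)$-Lipschitz maps, and $0\le G(a)\le z\le a$. The homogeneous extension is therefore $O(1)$-Lipschitz, by the inequality
$$\left\|\frac a{\|a\|}-\frac{a'}{\|a'\|}\right\|\le\frac{2\|a-a'\|}{\|a\|}.\tag{1}$$

Assume $\|a\|_*=1$, so that $\bar z\le1$. By Markov's inequality, the fraction of coordinates with $z_i>\bar z+\delta$ is at most $1/(1+\delta)$.

Suppose that $\|z-\bar z\|_*<c_0$. Since $0\le a-z\le\frac12$, we have $\|z\|_*\ge\frac12$, and hence $\bar z\ge\frac14$. Wherever $w_i<0$,
$$|w_i-\bar z|\le\tfrac12+\bar z\le3\bar z=3|z_i-\bar z|.$$
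Thus $\|w-\bar z\|_*<3c_0$. The two halves of $w$ differ by $(x-F(x))/2$, so
$$\|x-F(x)\|_*\le4\|w-\bar z\|_*<\varepsilon/2,$$
and $a$ is bad.

So if $a$ is not bad, then $y=z-\bar z$ satisfies $\|y\|_*\ge c_0$. Since $y\ge-1$ and $y$ has mean zero,
$$\|y^-\|_*^2\le\operatorname{mean}(y^-)=\operatorname{mean}(y^+)\le\|y^+\|_*\le1.$$
Hence $c_0^2\le2\|y^+\|_*$, and $\|G(a)\|_*\ge c_0^2/2-\delta=\delta$. ∎

**Lemma 5.** For each fixed $j$ there is an $O_j(1)$-Lipschitz map $G_j$ on $\mathbb R_+^{b^j}$ with $0\le G_j(a)\le a$. At most a $(1+\delta)^{-j}$ fraction of its output coordinates are nonzero. If the computation is clean, then $\|G_j(a)\|\ge\delta^j\|a\|$.

*Proof.* Let $G_0$ be the identity. To compute $G_j(a)$, split $a$ into $b$ equal blocks and apply $G_{j-1}$ to each, obtaining $v_1,\dots,v_b$. Put $r_i=\|v_i\|$, and output the blocks $G(r)_i\,v_i/r_i$, read as zero when $r_i=0$.

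The pointwise, support and norm bounds follow by induction from Lemma 4. By (1) and $G(r)_i\le r_i$, the $i$th output blocks for two inputs differ by at most $2\|v_i-v_i'\|+|G(r)_i-G(r')_i|$. This gives the Lipschitz bound. ∎

Fix an absolute constant $j\ge1$ with $(1+\delta)^{-j}\le\alpha$, and put $q=b^j$.

### 2.2 Selecting few coordinates

We alternate Lemma 5 with compression by an expander. The compression step is a nonlinear analogue of expander-based sparse recovery [BGIKS].

**Lemma 6.** There is an absolute constant $K$ such that, for every power of two $B\ge q$, there is a map $S:\mathbb R_+^B\to\mathbb R_+^B$ with these properties:

1. $S$ is $B^K$-Lipschitz in $\ell_\infty$.
2. $\operatorname{supp}S(a)\subseteq\operatorname{supp}a$ and $|\operatorname{supp}S(a)|\le q$.
3. If the computation is clean, then $\|S(a)\|_\infty\ge\|a\|_\infty$.

*Proof.* We define maps $R_N$ on $\mathbb R_+^N$ for $N=q,2q,\dots,B$. Let $R_q$ be the identity.

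For $N>q$, apply $G_j$ to each block of $q$ coordinates of $a$, obtaining a vector $v$ with at most $\alpha N$ nonzero entries. For each edge $(i,y)$ of the graph in Fact B, put
$$d_{iy}=\Big(v_i-\max_{i'\sim y,\ i'\ne i}v_{i'}\Big)^+,\qquad a'_y=\max_{i\sim y}d_{iy}.$$
Empty maxima are zero. Define
$$R_N(a)_i=\max_{y\sim i}\ \min\{d_{iy},\,R_{N/2}(a')_y\}.$$
For each $y$, at most one $d_{iy}$ is positive. By induction,
$$0\le R_N(a)\le a,\qquad|\operatorname{supp}R_N(a)|\le q,\qquad\|R_N(a)\|_\infty=\|R_{N/2}(a')\|_\infty.$$

Let $p_y\ge p'_y$ be the two largest entries of $v$ among the neighbors of $y$, padded with zeros if necessary. Then $a'_y=p_y-p'_y$. Apply the unique-neighbor bound to $\{i:v_i^2>\tau\}$ and integrate over $\tau>0$:
$$\frac D2\|v\|^2\le\sum_y\big(p_y^2-p_y'^2\big)\le2\sum_yp_ya'_y\le2\sqrt D\,\|v\|\,\|a'\|.$$
So $\|a'\|\ge\delta^j\|a\|/4$ in a clean computation. Also, $v\mapsto a'$ is $2\sqrt D$-Lipschitz, and each $d_{iy}$ is $2$-Lipschitz in $v$.

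Write $B=2^rq$. For an absolute constant $C\ge1$, it follows that $R_B$ is $C^r$-Lipschitz from $\ell_2$ to $\ell_\infty$, and that $\|R_B(a)\|_\infty\ge C^{-r}q^{-1/2}\|a\|$ in a clean computation. Take $S=C^r\sqrt q\,R_B$ and $K=2\log_2C+1$. ∎

The next step raises the dimension to any fixed power without increasing the Lipschitz constant.

**Lemma 7.** For $m=B^t$ there is a map $W:\mathbb R_+^m\to[0,1]^m$ with these properties:

1. $W$ is $B^K$-Lipschitz in $\ell_\infty$.
2. $\operatorname{supp}W(a)\subseteq\operatorname{supp}a$ and $|\operatorname{supp}W(a)|\le q^t$.
3. If $\|a\|_\infty\ge t$ and the computation is clean, then $\|W(a)\|_\infty=1$.

*Proof.* Place the coordinates of $a$ at the leaves of a complete $B$-ary tree of depth $t$. Let $M_u$ be the largest coordinate in the subtree of a node $u$. At each node $v$ of depth $h<t$, apply $S$ to the vector
$$\big((M_u-(t-h-1))^+\big)_{u\text{ child of }v}.$$
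Truncate the outputs at $1$ and use them as weights on the edges to the children. Let $W(a)_i$ be the least weight on the path from the root to leaf $i$.

Every input to $S$ is $1$-Lipschitz in $a$ for $\ell_\infty$, which gives property 1. Each node has at most $q$ child edges of positive weight, and such an edge leads to a child with $M_u>0$. This gives property 2.

If $M_v\ge t-h$ and the computation is clean, then some child edge of $v$ has weight $1$, and that child has $M_u>t-h-1$. Descending from the root proves property 3. ∎

### 2.3 A hard odd function on the cube

**Proposition 8.** Fix $0<\gamma<1/4$. From an End-of-Line instance one can construct in polynomial time a circuit $g:\{\pm1\}^m\to\mathbb Z^{n_0}$, where $m=\lambda^{O(1)}$ is a power of two and $n_0\le m^\gamma/4$, such that:

1. $g(-x)=-g(x)$.
2. Flipping one coordinate of $x$ changes each $g_i(x)$ by at most $1$.
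3. Any $x$ with $\|g(x)\|_\infty\le2m^{1/2-\gamma}$ yields a solution in polynomial time.

*Proof.* Fix integers $e>3/\gamma$ and $t\ge3K/\gamma$. Put $B=q^e$, $m=B^t$ and $s=q^t=m^{1/e}$.

Let $H$ be the Sylvester–Hadamard matrix of order $m$. (Hadamard matrices are used to color generalized Kneser graphs in [BCK].) Define
$$y=\frac{t\,Hx}{\sqrt m},\qquad z_i=\operatorname{sgn}(y_i)\,W(|y_1|,\dots,|y_m|)_i.$$
Then $z$ is odd in $x$ and has at most $s$ nonzero entries. Since $\|Hx\|=m$, we have $\|y\|_\infty\ge t$. So $\|z\|_\infty=1$ if the computation is clean.

The $i$th coordinate of $W$ vanishes when $y_i=0$. Hence $y\mapsto z$ is $B^K$-Lipschitz in $\ell_\infty$ on every closed orthant, and therefore everywhere. One flip of $x$ thus changes $z$ in $\ell_1$ by at most
$$\Lambda=4tsB^K/\sqrt m.$$

Let $r=s\log_2m$. For each of the first $r$ primes $p$ and each residue $\rho$ modulo $p$, put
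$$h_{p,\rho}(x)=\frac1{2\Lambda}\sum_{i\equiv\rho\ (\mathrm{mod}\ p)}z_i.$$
Each of these functions is odd and changes by at most $\frac12$ under a flip. The $r$th prime is at most $r^2$, so there are $n_0\le r^3=o(m^\gamma)$ of them.

A nonzero difference of two indices has fewer than $\log_2m$ prime factors. So each index in $\operatorname{supp}z$ is the only support index in its residue class for one of our primes. Consequently
$$\|h(x)\|_\infty\ge\frac{\|z\|_\infty}{2\Lambda}\ge\frac{m^{1/2-2\gamma/3}}{8t}\,\|z\|_\infty.\tag{2}$$

*Finite precision.* The computation of $h$ has $O(\log m)$ layers. Each is $\operatorname{poly}(m)$-Lipschitz and computable to any precision in polynomial time. The normalizations cause no difficulty, because a tiny vector has a tiny output, which can be replaced by zero.

Compute $\tilde h$ within $\frac14$ of $h$, and let $g(x)$ be $(\tilde h(x)-\tilde h(-x))/2$ rounded toward zero. Properties 1 and 2 follow, and $\|g-h\|_\infty\le\frac54$.

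*Decoding.* Let $\|g(x)\|_\infty\le2m^{1/2-\gamma}$, and consider the exact computation of $h(x)$. Suppose that every bad argument of $G$ in it has norm below $2^{-m}$. Then every call satisfies $\|G(a)\|\ge\delta\|a\|-2^{-m}$.

In the norm lower bounds of Lemmas 5–7, each layer multiplies this additive error by at most $\operatorname{poly}(m)$, while the support statements remain exact. Thus $\|z\|_\infty\ge1-o(1)$, which contradicts (2) for large $m$.

So some call has a bad argument of norm at least $2^{-m}$. Approximate all the polynomially many arguments to within $2^{-3m}$, normalize those that are large enough, and test the corresponding points. One of them is an $\varepsilon$-fixed point of $F$. ∎

### 2.4 Proof of Theorem 1

Let $x_T\in\{\pm1\}^m$ be the signed indicator of $T$. Define $2n_0$ utilities
$$u_i^\pm(T)=2|T|\pm g_i(x_T),$$
each shifted by a constant so that it vanishes at $\emptyset$. All marginal values lie in $\{1,2,3\}$, and
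$$u_i^\pm(T)-u_i^\pm(T^c)=2(2|T|-m)\pm2g_i(x_T).\tag{3}$$

**(a)** If $T$ is agreeable and has the stated size, then (3) gives $\|g(x_T)\|_\infty\le2|T|-m\le2m^{1/2-\gamma}$.

To obtain submodular utilities, replace each $u$ by $1-2^{-u}$, which preserves preferences. Its marginals at $T$ lie in $[2^{-u(T)-1},2^{-u(T)}]$. Since $u$ grows by at least $1$ with every item, the new function is submodular.

**(b)** Color $A$ by a pair $(i,\sigma)$, with $\sigma=\pm1$, such that $\sigma g_i(x_A)=\|g(x_A)\|_\infty$. If $A$ and $A'$ are disjoint $k$-sets, then $x_{A'}$ and $-x_A$ differ in $m-2k$ coordinates. If they also have the same color, then
$$\|g(x_A)\|_\infty+\|g(x_{A'})\|_\infty=\sigma\big(g_i(x_{A'})-g_i(-x_A)\big)\le m-2k\le2m^{1/2-\gamma}.$$

**(c)** In a consensus halving up to $c$ goods, both expressions in (3) have absolute value at most $3c$. So $\|g(x_T)\|_\infty\le3c/2$.

In each case Proposition 8 recovers a solution. Each query, and the final decoding, uses $\operatorname{poly}(m)$ evaluations of $F$. Since $\lambda=m^{\Omega(1)}$, Fact A gives the query bounds. ∎

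## 3. A circle version of Borsuk–Ulam is in PPADS

The usual proofs of Lovász's theorem use an involution and a parity argument, which places Kneser in PPA. We will use a circle action instead. The circle version of the Borsuk–Ulam theorem is classical [FHR]. Here we turn it into a flow problem.

Write $e(t)=e^{2\pi\mathrm it}$ and $\Sigma=\{z\in\mathbb C^{N+1}:\sum_j|z_j|=1\}$. Represent points of $\Sigma$ as $z_j=\mu_je(\theta_j)$ for $0\le j\le N$, with $\mu$ in the simplex $\Delta^N$.

A function specified by an instance of size $I$ is *effective* if it can be evaluated to within $2^{-r}$ in time $\operatorname{poly}(I,r)$, and arguments within $2^{-\operatorname{poly}(I,r)}$ have values within $2^{-r}$.

**Lemma 9.** Let $f:\Sigma\to\mathbb C^N$ be effective, with $\|f\|_\infty\le1$ and
$$f_i(e(t)z)=e(w_it)f_i(z),$$
where $N$ and the $w_i$ are positive integers bounded by $\operatorname{poly}(I)$. Then finding $z$ with $\|f(z)\|_\infty\le\varepsilon$ reduces to Sink-of-Line in time $\operatorname{poly}(I,\log(1/\varepsilon))$.

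*Proof.* Below, "poly" means polynomial in $I$ and $\log(1/\varepsilon)$.

**Step 1: smoothing.** Extend $f$ positively homogeneously to $\mathbb C^{N+1}=\mathbb R^d$. Take $d+1$ cubic grids of side $\rho$, the $s$th shifted by $s\rho/(d+1)$ in every coordinate. A given coordinate of a point is closer than $\rho/(2d+2)$ to a wall in at most one grid. So in some grid the point is at least that far from all walls.

On each cube, with local coordinates $\xi\in[0,1]^d$, place the bump $\prod_a(\xi_a(1-\xi_a))^5$, extended by zero. At any point, at most $d+1$ bumps are nonzero, and their sum is at least $(4d+4)^{-5d}$.

Let $g$ be the average, weighted by these bumps, of fixed rational approximations to $f$ at the cube centers. With $\rho=2^{-\mathrm{poly}}$ we can ensure that $\|g-f\|_\infty\le\varepsilon/4$ on $\Sigma$. Restore the symmetry by setting
$$\tilde f_i(\mu,\theta)=\sum_{j=0}^N\mu_j\,e(w_i\theta_j)\,g_i\big(e(-\theta_j)z\big).$$
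This function has the following properties.

* It is within $\varepsilon/4$ of $f$.
* Adding $t$ to every $\theta_j$ multiplies $\tilde f_i$ by $e(w_it)$.
* On the face $\mu_j=0$, it is independent of $\theta_j$.
* It is $C^4$ in $(\mu,\theta)$. Its derivatives of order at most four are bounded by $2^{\mathrm{poly}}$ and are computable to any precision in polynomial time.

**Step 2: a vector field of divergence one.** Fix $\theta_0=0$ and work on $M=\Delta^N\times(\mathbb R/\mathbb Z)^N$. Where $\tilde f\ne0$, define
$$\alpha=\sum_{j=1}^N\mu_j\,d\theta_j,\qquad\beta=\frac1{\sum_i|\tilde f_i|^2}\sum_{i=1}^N\frac{\operatorname{Im}\big(\overline{\tilde f_i}\,d\tilde f_i\big)}{2\pi w_i}.$$
Orient $M$ so that $(d\alpha)^N=N!\,\mathrm{vol}$.

The form $\beta$ is the pullback under $\tilde f$ of a smooth form on $\mathbb C^N\setminus\{0\}$. Where all coordinates $\zeta_i$ are nonzero, that form equals $\sum_ir_i\,d\psi_i$, with $r_i=|\zeta_i|^2/\|\zeta\|^2$ and $\psi_i=\arg\zeta_i/(2\pi w_i)$. Since $\sum_idr_i=0$,
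$$\Big(\sum_idr_i\wedge d\psi_i\Big)^N=N!\bigwedge_i(dr_i\wedge d\psi_i)=0.$$
By continuity, this top power vanishes on all of $\mathbb C^N\setminus\{0\}$. Hence $(d\beta)^N=0$, and the form
$$\eta=(\alpha-\beta)\wedge\sum_{r=0}^{N-1}(d\alpha)^r\wedge(d\beta)^{N-1-r}$$
satisfies $d\eta=N!\,\mathrm{vol}$.

We claim that $\eta$ restricts to zero on each boundary face of $M$.

* On $\mu_j=0$ with $j\ge1$, take $X=\partial/\partial\theta_j$. Then $\alpha(X)=\beta(X)=0$.
* On $\mu_0=0$, take $X=\sum_{j\ge1}\partial/\partial\theta_j$. There $\tilde f$ is independent of $\theta_0$, so $X\tilde f_i=2\pi\mathrm iw_i\tilde f_i$. Hence $\alpha(X)=\beta(X)=1$.

In both cases, the restrictions of $\alpha$ and $\beta$ to the face are invariant under $X$. Cartan's formula gives $\iota_Xd\alpha=\iota_Xd\beta=0$ there, so $\iota_X\eta=0$. Since $\eta$ has top degree on the face and $X\ne0$, the claim follows.

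Define $V$ by $\iota_V\mathrm{vol}=\eta/N!$. Wherever $\tilde f\ne0$, this vector field has divergence $1$ and is tangent to $\partial M$.

Where $\|\tilde f\|_\infty\ge\varepsilon/8$, the field $V$ and its first two derivatives are bounded by $2^{\mathrm{poly}}$. There $V$ is also computable to any precision in polynomial time, because
$$\eta=N\int_0^1(\alpha-\beta)\wedge\big(\tau\,d\alpha+(1-\tau)\,d\beta\big)^{N-1}\,d\tau.$$
Each coefficient of the integrand is $\pm(N-1)!$ times the Pfaffian of a bordered $2N\times2N$ matrix. It is a polynomial in $\tau$ of degree less than $N$, so it can be integrated by interpolation.

**Step 3: an integer flow.** Use the partial sums $u_j=\mu_1+\dots+\mu_j$ as coordinates, so that $\Delta^N=\{0\le u_1\le\dots\le u_N\le1\}$. Divide $M$ into cells, each the product of a simplex of the Freudenthal triangulation with grid spacing $h$ and a cube of side $h$ in the torus. Each cell has volume $h^{2N}/N!$ and $3N+1$ facets, and its neighbors are computable in polynomial time.

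Call a cell *terminal* if it contains a point with $\|\tilde f\|_\infty\le\varepsilon/2$. For small enough $h=2^{-\mathrm{poly}}$, every point of a terminal cell is a solution.

For adjacent cells $\sigma,\sigma'$, estimate $\|\tilde f\|_\infty$ to within $\varepsilon/8$ at the centroid $x$ of their common facet. If the estimate is at most $\varepsilon/4$, both cells are terminal, and we set $J(\sigma,\sigma')=0$. Otherwise, let $J(\sigma,\sigma')$ be an integer within $1$ of
$$h^{-(2N+1)}\cdot\operatorname{area}(\sigma\cap\sigma')\cdot\langle V(x),\mathbf n\rangle,$$
where $\mathbf n$ is the unit normal pointing out of $\sigma$. Compute this for one canonical order of each pair, and negate it for the other order. Then $J$ is antisymmetric and $|J|\le2^{\mathrm{poly}}$.

The centroid rule is exact for affine functions. So on each facet of a nonterminal cell it approximates the true flux to within $Ch^{2N+1}$, where $C=2^{\mathrm{poly}}$ is independent of $h$. Facets on $\partial M$ carry no flux. By the divergence theorem, every nonterminal cell satisfies
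$$\sum_{\sigma'}J(\sigma,\sigma')\ge\frac1{h\,N!}-(3N+1)(C+1)>0$$
for a suitable $h=2^{-\mathrm{poly}}$.

**Step 4: Sink-of-Line.** Take as nodes the units of flow $(\sigma,\sigma',a)$, with $1\le a\le J(\sigma,\sigma')$. At each cell, order the incoming units and the outgoing units lexicographically. Join the $r$th incoming unit to the $r$th outgoing unit whenever both exist. Predecessors and successors are computable in polynomial time using prefix sums.

A unit with no successor enters a cell of negative net outflow, and that cell must be terminal. To obtain a source, inspect any fixed cell. If its net outflow is not positive, it is terminal and we are done. Otherwise its last outgoing unit has no predecessor. If this unit also has no successor, we are again done. If it has one, it is the required source. ∎

## 4. Proof of Theorem 2

Let $K(m,k)$ be colored with colors in $[n]$, where $n=m-2k+1$. Put $p=8m$ and $N=np$.

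We associate with each $z\in\Sigma$ a periodic process in which the $m$ elements switch between two sides, with few switches in total. Rotating $z$ shifts time. Each color then gives a periodic signal, and Lemma 9 makes all low Fourier coefficients of these signals small. We show that this forces a monochromatic edge.

### 4.1 A process with few switches

Given $z=(\mu_je(\theta_j))_j$, put the density $\mu_j+\frac1{2m(N+1)}$ on $[j,j+1)$ for $0\le j\le N$. Let $0=s_0<s_1<\dots<s_m=N+1$ cut this measure into $m$ equal parts. Define
$$\nu_{\ell j}=\mu_j\cdot\operatorname{length}\big([j,j+1]\cap[s_{\ell-1},s_\ell]\big).$$
Each part has mass at least $1/m$, and the added uniform measure has total mass $1/(2m)$. So $\sum_j\nu_{\ell j}\ge1/(2m)$.

For $\ell\in[m]$ and $t\in\mathbb R/\mathbb Z$, set
$$P_\ell(t)=\sum_{j=0}^N\sum_{q\in\mathbb Z}\nu_{\ell j}\,\big(1-|q-j-1+s_{\ell-1}|\big)^+\cos\big(2\pi(2q+1)(t+\theta_j)\big).$$
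Then $P_\ell(t+\frac12)=-P_\ell(t)$, and replacing $z$ by $e(t')z$ replaces $P_\ell(t)$ by $P_\ell(t+t')$.

**Lemma 10.** Each $P_\ell$ has degree at most $2(s_\ell-s_{\ell-1})+5$, and has a frequency with amplitude at least $1/(4m(N+1)^2)$. Its coefficients are $\operatorname{poly}(m)$-Lipschitz in $z$.

*Proof.* If $\nu_{\ell j}>0$, then $0<j+1-s_{\ell-1}<s_\ell-s_{\ell-1}+1$. So only terms with $0\le q<s_\ell-s_{\ell-1}+2$ occur. This gives the degree bound.

Write $1-s_{\ell-1}=a+\tau$, with $a\in\mathbb Z$ and $0\le\tau<1$. Abbreviate $\nu_j=\nu_{\ell j}$, and put $\nu_{-1}=\nu_{N+1}=0$. The amplitude at $q=j+a$ is at least
$$|(1-\tau)\nu_j-\tau\nu_{j-1}|.$$
The sequence $(\nu_j)$ starts and ends at zero, and it reaches at least $1/(2m(N+1))$. So it has both an upward step and a downward step of size at least $1/(2m(N+1)^2)$. Use the upward step if $\tau\le\frac12$, and the downward step otherwise.

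Finally, the cut points are $\operatorname{poly}(m)$-Lipschitz in $z$, because the density is at least $1/\operatorname{poly}(m)$. The map $\mu e(\theta)\mapsto\mu e(w\theta)$ is $w$-Lipschitz for each positive integer $w$. The last assertion follows. ∎

A nonzero trigonometric polynomial of degree $d$ has at most $2d$ zeros. So the total number of zeros of $P_1,\dots,P_m$ is at most
$$4(N+1)+10m<4np+2p.$$
Put
$$\kappa=\frac1{2n+2},\qquad\omega=\frac1{4p(1-\kappa)},\qquad y_\ell(t)=\frac1\omega\int_t^{t+\omega}\operatorname{sgn}P_\ell(u)\,du.$$
The average number of zeros in a window of length $\omega$ is less than $(4np+2p)\omega=n+1$. Hence some window contains at most $n$ zeros.

At the start of that window, at least $m-n=2k-1$ coordinates of $y$ equal $\pm1$. After shifting time by $\frac12$ if necessary, at least $k$ of them equal $1$.

In particular, $y$ is *admissible*, meaning that:

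* $y(t+\frac12)=-y(t)$;
* every coordinate of $y$ is $(2/\omega)$-Lipschitz;
* at some time, at least $k$ coordinates of $y$ are at least $1-\kappa/2$.

### 4.2 The color signals

Let $y$ be any admissible path. For $v\in(1-\kappa,1)$, let $A(t,v)$ be the set of the $k$ smallest indices $\ell$ with $y_\ell(t)>v$. It is undefined if there are fewer than $k$ such indices. Labeling by a canonical $k$-subset is familiar from combinatorial proofs of Kneser-type theorems (see [M, H3]). For $i\in[n]$, define
$$\Phi_i(t)=\kappa^{-1}\operatorname{length}\{v:A(t,v)\text{ is defined and has color }i\},\qquad\varphi_i(t)=\Phi_i(t)-\Phi_i(t+\tfrac12).$$
The value $\Phi_i(t)$ is $\kappa^{-1}$-Lipschitz as a function of $y(t)$ in $\ell_1$. So $\varphi_i$ is $\Lambda$-Lipschitz in $t$, where $\Lambda=4m/(\kappa\omega)$. Write $\widehat\varphi_i(w)=\int_0^1\varphi_i(t)e(-wt)\,dt$.

The next proof is a quantitative form of the classical Sturm–Hurwitz argument.

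**Lemma 11.** If no two of the sets $A(t,v)$ form a monochromatic edge, then for some $i\in[n]$ and some $w\in\{1,3,\dots,2p-1\}$,
$$|\widehat\varphi_i(w)|\ge\varepsilon_0:=\frac{(4p)^{-4p}}{4n^2\Lambda}.$$

*Proof.* Suppose that $\Phi_i(t)>0$ and $\Phi_i(t'+\frac12)>0$. The corresponding sets of color $i$ share an element $\ell$. Then $y_\ell(t)>1-\kappa$ and $y_\ell(t')<-(1-\kappa)$, so
$$\operatorname{dist}(t,t')>(1-\kappa)\omega=\frac1{4p}.\tag{4}$$

By admissibility, $\sum_i\Phi_i(t_0)\ge\frac12$ at some time $t_0$. Choose $i$ with $\Phi_i(t_0)\ge1/(2n)$, and write $\varphi=\varphi_i$. By (4), $\Phi_i(t_0+\frac12)=0$. So $\varphi(t_0)\ge1/(2n)$, and therefore $\int|\varphi|\ge1/(4n^2\Lambda)$.

The sets $\{\varphi>0\}$ and $\{\varphi<0\}$ are both nonempty. By (4), each passage from one to the other around the circle crosses an arc of length at least $1/(4p)$ on which $\varphi=0$. The number of these arcs is an even number $2d\le4p$. Let $t_1,\dots,t_{2d}$ be their midpoints, and put
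$$Q(t)=\pm\prod_{s=1}^{2d}\sin\pi(t-t_s),$$
with the sign chosen so that $Q\varphi\ge0$.

This is a trigonometric polynomial of period $1$ and degree $d\le2p$. The absolute values of its Fourier coefficients sum to at most $1$. Wherever $\varphi\ne0$, each factor has absolute value at least $1/(4p)$. Hence
$$\max_{|w|\le2p}|\widehat\varphi(w)|\ge\int Q\varphi\ge\varepsilon_0.$$
The even coefficients of $\varphi$ vanish, and $|\widehat\varphi(-w)|=|\widehat\varphi(w)|$. The lemma follows. ∎

### 4.3 The reduction

Using the path $y$ associated with $z$, define
$$f(z)=\big(\widehat\varphi_i(w)\big)_{i\in[n],\ w\in\{1,3,\dots,2p-1\}}\in\mathbb C^N.$$
Then $\|f\|_\infty\le1$ and $f_{i,w}(e(t)z)=e(wt)f_{i,w}(z)$. We check that $f$ is effective.

Let $P=P_\ell$. By Lemma 10, it has degree at most $D=2N+7$ and a Fourier coefficient of modulus at least $a=1/\operatorname{poly}(m)$. Factor
$$e(Dt)P(t)=c\prod_\zeta(e(t)-\zeta),$$
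with at most $2D$ factors. Then $|c|\prod_\zeta(1+|\zeta|)\ge a$.

Let $0<\rho\le\frac12$. If $\zeta=0$, or if $t$ is at circular distance at least $\rho$ from $\arg\zeta/2\pi$, then $|e(t)-\zeta|\ge2\rho(1+|\zeta|)$. Thus
$$|P(t)|\ge a(2\rho)^{2D}\quad\text{outside a set of measure at most }4D\rho.$$
So changing the coefficients by $2^{-\operatorname{poly}(m,r)}$ changes $\operatorname{sgn}P$ on a set of measure at most $2^{-r}$. With Lemma 10, this gives the required modulus of continuity for $y$ and for $f$.

To evaluate $f$, approximate each $P_\ell$ by a trigonometric polynomial with rational coefficients and odd frequencies. Locate its sign changes by real root isolation in the variable $\tan\pi t$. Round them to rationals, preserving the antisymmetry under $t\mapsto t+\frac12$.

The window averages of the resulting $\pm1$ step functions form a rational piecewise linear path $\tilde y$ with polynomially many pieces. We can make it uniformly $2^{-r}$-close to $y$ in time $\operatorname{poly}(m,r)$. It is admissible once $2^{-r}\le\kappa/2$, because $k$ coordinates of $y$ equal $1$ at some time.

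The graphs of $\tilde y_1,\dots,\tilde y_m$ form a planar arrangement of polynomial size. The sets $A(t,v)$ for $\tilde y$ are constant on its faces, so they can all be listed in polynomial time. The corresponding signals are explicit piecewise linear functions, and their Fourier coefficients can be computed to any precision. Hence $f$ is effective.

Since $\log(1/\varepsilon_0)=\operatorname{poly}(m)$, Lemma 9 reduces finding $z$ with $\|f(z)\|_\infty\le\varepsilon_0/4$ to Sink-of-Line. Given such a $z$, compute an admissible $\tilde y$ so close to $y$ that all its coefficients in Lemma 11 have modulus at most $\varepsilon_0/2$. By that lemma, its list of sets contains a monochromatic edge, which we find by checking all pairs. This proves that Kneser is in PPADS.

Finally, Agreeable-Set reduces to Kneser by the argument of [S]. Let $n$ now be the number of agents, and put $k=\lceil(m-n)/2\rceil$. If $k\le0$, then either $[m]$ is a solution or the pair $\emptyset\subseteq[m]$ violates monotonicity.

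Otherwise $n\le m-2k+1$. Color a $k$-set $A$ by the least $i$ with $u_i(A)>u_i(A^c)$, or by $1$ if there is no such $i$. Given a monochromatic edge $A,B$, either one of $A^c,B^c$ is a solution, or some $i$ has both $u_i(A)>u_i(A^c)$ and $u_i(B)>u_i(B^c)$. In the latter case, one of the inclusions $B\subseteq A^c$ and $A\subseteq B^c$ violates monotonicity. ∎

## 5. The exponent 1/2 is optimal

**Proposition 12.** For $n$ monotone utilities, a randomized polynomial-time algorithm finds an agreeable set of size $m/2+O(n\sqrt{m\log(2n)})$ with probability at least $2/3$.

*Proof.* We use the computational concentration theorem of Etesami, Mahloujifar and Mahmoody [EMM]. Its algorithm has a membership oracle for a subset of $\{0,1\}^m$ of density at least $\frac12$, and receives a uniformly random point. In time $\operatorname{poly}(m,1/\delta)$, with probability at least $1-\delta$, it finds a member of the subset within Hamming distance $O(\sqrt{m\log(2/\delta)})$ of that point.

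The family of sets agreeable to agent $i$ is upward closed and has density at least $\frac12$. Draw one uniformly random set $X$. Apply the theorem to $X$ for each agent, with $\delta=1/(6n)$, obtaining sets $Y_1,\dots,Y_n$.

By a union bound and Chebyshev's inequality, with probability at least $2/3$ all these runs succeed and $|X|\le m/2+2\sqrt m$. In that case $X\cup Y_1\cup\dots\cup Y_n$ is agreeable and has the stated size. ∎

With at most $m^\gamma$ agents, an excess of $O(m^{1/2+\gamma}\sqrt{\log m})$ items over $m/2$ is therefore achievable in randomized polynomial time, while an excess of $m^{1/2-\gamma}$ is PPAD-hard.
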